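\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Katok's Intermediate Entropy Conjecture for Homogeneous and Partially Hyperbolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

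\begin{abstract}
Katok conjectured that a $C^2$ diffeomorphism has ergodic measures of every entropy below its topological entropy. This is now known to be false in general. We prove it for every affine diffeomorphism of a compact quotient of a connected Lie group by a lattice.

We also prove it for partially hyperbolic diffeomorphisms with one-dimensional center that have one minimal strong foliation, and throughout a $C^1$ neighborhood of the time-one map of any transitive Anosov flow. These results come from a construction of ergodic measures with exactly prescribed unstable entropy, which applies to every partially hyperbolic diffeomorphism and needs neither periodic orbits nor specification.

Finally, we show that the conjecture fails for partially hyperbolic diffeomorphisms in every center dimension greater than one.
\end{abstract}

\tableofcontents

\section{Introduction}

The variational principle identifies the supremum of the entropies of ergodic measures, but it says nothing about the smaller values. For a diffeomorphism $f$ of a closed manifold, put
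$$
\cH(f)=\{h_\mu(f):\mu\text{ is an ergodic invariant probability measure}\}.
$$
Katok's horseshoe theorem \cite{Katok} gives $[0,\htop(f))\subset\cH(f)$ for $C^2$ surface diffeomorphisms, and he conjectured the same inclusion in all dimensions. Lin and Tian \cite{LT} recently constructed smooth counterexamples in every dimension at least three. This raises the question of which structure is responsible for the many positive results:
\begin{quote}
\itshape
Does a uniformly expanding foliation force the existence of ergodic measures of all intermediate entropies?
\end{quote}

One line of earlier work concerns algebraic systems. Quas and Soo \cite{QS} deduced ergodic universality, and hence intermediate entropies, from almost weak specification and two regularity conditions. This covers ergodic toral automorphisms. Guan, Sun and Wu \cite{GSW} verified almost weak specification for a class of homogeneous systems. Huang, Xu and Xu \cite{HXX} treated the affine maps of nilmanifolds that have a periodic point. Sun \cite{Sun} proved the conjecture for asymptotically entropy expansive systems with the approximate product property. A general affine map of a homogeneous space has neither a periodic point nor any of these orbit-gluing properties.

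A second line concerns partially hyperbolic diffeomorphisms with one-dimensional center. Ures \cite{Ures} used a semiconjugacy to treat a class with hyperbolic linear part. Yang and Zhang \cite{YZ} obtained intermediate entropies on an open and dense subset of the robustly transitive nonhyperbolic systems. Zhang \cite{Zhang} obtained them near mostly expanding systems with a minimal strong stable foliation. D\'iaz, Gelfert, Rams and Zhang \cite{DGRZ} realized them on level sets of the center exponent, assuming that both strong foliations are minimal and that there are blender-horseshoes. In that setting Hou and Tian \cite{HT} constructed analytic paths of such measures. These arguments draw on a hyperbolic factor or on hyperbolicity in the center direction.

The purpose of this article is to prescribe entropy using the unstable foliation itself. We start from the device of \cite{HT}. There, one adds an observable whose extreme level carries no entropy, and moves along the associated equilibrium states until the desired entropy is reached. We carry out this procedure separately on each unstable plaque.

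Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$. A diffeomorphism $f$ is \emph{partially hyperbolic} if it has an invariant dominated splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s\ne0$ uniformly contracted and $E^u\neq0$ uniformly expanded. We denote the strong foliations by $W^s$ and $W^u$, and the open ball of radius $r$ in the leaf of $x$ by $W^u_r(x)$. The entropy of an invariant measure $\mu$ along $W^u$ is denoted by $h^u_\mu(f)$. Define the \emph{least unstable growth rate}
$$
\gamma(f)=\limsup_{n\to\infty}\frac1n\log v_n,
\qquad
v_n=\inf_{x\in M}\vol^u\bigl(f^nW^u_1(x)\bigr),
$$
where $\vol^u$ is the leaf volume. Uniform expansion gives $\gamma(f)>0$.

Our first result makes no assumption on the center.

\begin{theoremalph}\label{thm-A}
Let $f$ be a $C^2$ partially hyperbolic diffeomorphism. For every $0\le h<\gamma(f)$ there is an ergodic measure $\mu$ with $h^u_\mu(f)=h$.
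\end{theoremalph}

This settles the conjecture for affine maps. Let $\Gamma$ be a discrete cocompact subgroup of a connected Lie group $G$. A diffeomorphism of $G/\Gamma$ is \emph{affine} if it has the form $g\Gamma\mapsto a\Phi(g)\Gamma$, where $a\in G$ and $\Phi$ is an automorphism of $G$ with $\Phi(\Gamma)=\Gamma$.

\begin{theoremalph}\label{thm-B}
Every affine diffeomorphism $f$ of $G/\Gamma$ satisfies $\cH(f)=[0,\htop(f)]$.
\end{theoremalph}

We turn to nonlinear systems. Call a strong foliation \emph{dynamically minimal} if $M$ is the only nonempty compact $f$-invariant union of its leaves. Every minimal strong foliation has this property.

\begin{theoremalph}\label{thm-C}
Let $f$ be a $C^2$ partially hyperbolic diffeomorphism with $\dim E^c=1$. Then $[0,\gamma(f))\subset\cH(f)$. Moreover,
$$
\cH(f)=[0,\htop(f)]
$$
under either of the following conditions:
\begin{enumerate}
\item[(H1)] at least one of $W^s$ and $W^u$ is dynamically minimal;
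\item[(H2)] $f$ is sufficiently $C^1$ close to the time-one map of a transitive Anosov flow.
\end{enumerate}
\end{theoremalph}

As far as the set $\cH(f)$ of a $C^2$ map is concerned, (H1) removes the mostly expanding assumption of \cite{Zhang}, as well as the blender-horseshoes and one of the two minimality assumptions of \cite{DGRZ}. In (H2) no exceptional maps are excluded from the neighborhood. The first assertion shows in particular that a one-dimensional center always guarantees a measure of zero entropy.

Without restrictions on the center, the answer to our question is negative.

\begin{theoremalph}\label{thm-D}
Let $h_0=\log\frac{3+\sqrt5}{2}$. For every $k\ge2$ and every $H>h_0$ there is a $C^\infty$ partially hyperbolic diffeomorphism $f$ of a closed $(k+2)$-manifold with $\dim E^c=k$ and
$$
\cH(f)=[0,h_0]\cup\{H\}.
$$
\end{theoremalph}

We do not decide whether the values between $\gamma(f)$ and $\htop(f)$ are always attained when $\dim E^c=1$ and neither (H1) nor (H2) holds.

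\subsection*{Methods of proof}

The image of an unstable plaque under a large iterate $f^n$ crosses many plaques of a fixed family. Choosing one of them at random defines a Markov chain, and each path of the chain determines an orbit of $f$. On the set of possible choices we introduce an auxiliary observable whose maximum is attained at most $d$ times. The entropy of its Gibbs distributions decreases strictly from a value greater than $nh$ to a value at most $\log d$. So each plaque has a unique temperature at which the entropy equals $nh$, and this temperature depends continuously on the plaque. Every stationary measure of the resulting chain then gives unstable entropy $h$. In particular, no uniqueness or continuity of equilibrium states is required. The value zero is reached by an additional compactness argument.

The auxiliary observable is adapted from \cite{HT}. The chains are close in spirit to Keane's $g$-measures \cite{Keane} and to Furstenberg's chains on trees \cite{Furstenberg}.

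For (H1) we follow center arcs along typical orbits of a measure of large entropy, using the central models of Crovisier \cite{Crovisier}. If arcs stay short for long times, minimality transfers the entropy to every unstable disc. Otherwise the arcs expand enough to run the same construction for $f^{-1}$ in a single box.

Theorem \ref{thm-D} modifies the variable-speed examples of Hua, Saghin and Xia \cite{HSX}. As in \cite{LT}, the unwanted entropy is carried by an isolated invariant set.

\subsection*{Outline of the paper}

Section \ref{sec-pre} collects facts on entropy and center plaques. Section \ref{sec-unstable} proves a local realization result, Theorem \ref{thm-E}, and deduces Theorems \ref{thm-A} and \ref{thm-B}. Section \ref{sec-center} proves Theorem \ref{thm-C}, and Section \ref{sec-gap} proves Theorem \ref{thm-D}.

\section{Preliminaries}\label{sec-pre}

Let $f$ be $C^2$ and partially hyperbolic. We use an adapted metric, so that for some $\lambda>1$ the map $f$ expands $W^u$, and $f^{-1}$ expands $W^s$, by a factor at least $\lambda$. The number $\gamma(f)$ does not depend on the metric. We write $d^u$ for distance along unstable leaves. Unstable balls of a given radius have volume bounded above and below by positive constants. The space of invariant probability measures is $\cM_f(M)$, and $S_n\psi=\sum_{j<n}\psi\circ f^j$.

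\subsection{Unstable entropy}

A measurable partition is \emph{subordinate} to $W^u$ if, for almost every $z$, the atom of $z$ lies in $W^u(z)$ and contains a neighborhood of $z$ in this leaf. Put
$$
B^u_k(z,\varepsilon)=\{z'\in W^u(z):d^u(f^jz,f^jz')<\varepsilon\text{ for }0\le j\le k\}.
$$

\begin{proposition}\label{prop-unstable}
The following statements hold.
\begin{enumerate}
\item Let $\mu$ be ergodic, with conditional measures $\mu_z$ for a measurable partition subordinate to $W^u$. For $\mu$-almost every $z$,
$$
h^u_\mu(f)=\lim_{\varepsilon\to0}\liminf_{k\to\infty}-\frac1k\log\mu_z\bigl(B^u_k(z,\varepsilon)\bigr).
$$
Moreover $h^u_\mu(f)\le h_\mu(f)$, with equality if $\mu$ has no positive Lyapunov exponent along $E^c$; see \cite[Section 7]{LY} and \cite{HHW}.
\item The function $\mu\mapsto h^u_\mu(f)$ is affine and upper semicontinuous on $\cM_f(M)$, and $h^u_\mu(f^n)=nh^u_\mu(f)$; see \cite{HHW,Yang}. In particular, $h^u_\mu(f)$ is the average of the unstable entropies of the ergodic components of $\mu$.
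\end{enumerate}
\end{proposition}

\subsection{Hyperbolic measures}

If an ergodic measure $\mu$ of a $C^2$ diffeomorphism has positive entropy and no zero exponent, there are horseshoes with entropy arbitrarily close to $h_\mu(f)$. This is Katok's theorem \cite{Katok}; see \cite{Gelfert} for arbitrary dimension. A horseshoe carries ergodic measures of all entropies up to its own, so in this case $[0,h_\mu(f)]\subset\cH(f)$.

\begin{lemma}\label{lem-reduction}
Suppose that $\dim E^c=1$. If $\mu$ is ergodic, then $h^u_\mu(f)\in\cH(f)$.
\end{lemma}

\begin{proof}
There is nothing to prove if $h^u_\mu(f)=h_\mu(f)$. Otherwise Proposition \ref{prop-unstable} shows that $h^u_\mu(f)<h_\mu(f)$ and that the center exponent is positive. Then Katok's theorem applies.
\end{proof}

\subsection{Center plaques}\label{subsec-plaques}

Suppose that $\dim E^c=1$. Let $\hat M$ be the set of unit vectors in $E^c$, and let $\hat f$ be the map induced on it by $Df$. The plaque family theorem \cite[Theorem 5.5]{HPS}, in the form used in \cite{Crovisier}, gives $C^1$ arcs $c_v$, $v\in\hat M$, of a fixed length, with the following properties. They are parametrized by arclength and depend continuously on $v$ in the $C^1$ topology. The arc $c_v$ starts at the base point of $v$ with velocity $v$. For some $\ell_0>0$,
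$$
f(c_v(t))=c_{\hat fv}(g_v(t))\qquad(0\le t\le\ell_0),
$$
where $g_v$ is continuous and strictly increasing, and $g_v(0)=0$. We call $c_v[0,\ell_0]\cup c_{-v}[0,\ell_0]$ a \emph{center plaque}.

\begin{lemma}\label{lem-crossing}
If $\ell_0$ is small, there is $C\geq1$ with the following property. Let $c$ be an arc of length $\ell$ in a center plaque, and let $y$ be within distance $\ell/C$ of its midpoint. Then $W^u_\ell(y)$ meets $W^s_\ell(p)$ for some $p\in c$. The same holds with $s$ and $u$ interchanged.
\end{lemma}

\begin{proof}
Use the exponential chart at the midpoint, and parametrize $c$ by arclength with the midpoint at $t=0$. Let $e$ be the unit center vector at the midpoint close to $c'(0)$. Local strong leaves are graphs over $E^s$ and $E^u$. Let $P(t,a)\in W^s(c(t))$ be the point whose displacement from $c(t)$ has $E^s$-component $a$. Define $Q(b)\in W^u(y)$ similarly for $b\in E^u$.

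Fix a small constant $\kappa>0$. On the ball of radius $\kappa\ell$, the continuous map $P(t,a)-Q(b)$ differs from the linear isomorphism $te+a-b$ by at most $\theta\kappa\ell+O(\ell/C)$. Here $\theta\to0$ as $\ell_0\to0$, uniformly. For small $\ell_0$ and large $C$, Brouwer's theorem gives a zero.
\end{proof}

\section{Ergodic measures with prescribed unstable entropy}\label{sec-unstable}

We first prove a local statement. It gives the positive values in Theorem \ref{thm-A}, and it will be used again in Section \ref{sec-center}.

\subsection{Statement in local form}

\begin{definition}
A \emph{section} is a finite union $\cT$ of pairwise disjoint sets of the form $D\times\{u\}$, each in a foliation box of $W^u$, where $D$ is a closed disc in the transverse factor. The union of the interiors of these discs is $\Int\cT$.

It is an \emph{$r$-section} if distinct points of $\cT$ on the same leaf have $d^u$-distance greater than $6r$. We always take $r$ so small that every unstable ball of radius $3r$ lies in a foliation box. A section is \emph{complete} if, for some $R$, every point of $M$ is within $d^u$-distance $R$ of $\Int\cT$.
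\end{definition}

By compactness, every section is an $r$-section for some $r>0$. Fix such a section and an integer $n$ with $\lambda^n\ge3$, and put $F=f^n$. We say that $y$ is a \emph{successor} of $x\in\cT$ if
$$
y\in\Int\cT\qquad\text{and}\qquad F^{-1}y\in W^u_r(x).
$$

\begin{theoremalph}\label{thm-E}
Suppose that $e^{nh}>d$ and that every point of $\cT$ has more than $e^{nh}$ successors. Then $f$ has an ergodic measure $\mu$ with $h^u_\mu(f)=h$.
\end{theoremalph}

\subsection{Auxiliary lemmas}

\subsubsection{Sections and transition kernels}

\begin{lemma}\label{lem-complete}
Complete sections exist.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many compact product sets $D'\times U'$, each inside a foliation box, and treat them in turn. The section constructed so far meets each plaque $\{a\}\times U'$ in a finite set. Hence each $a\in D'$ is interior to a closed disc $D_a$ such that some slice $D_a\times\{u_a\}$ misses that section. Choose finitely many of these discs whose interiors cover $D'$. Move their heights $u_a$ slightly to make them distinct, and add the slices to the section.
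\end{proof}

Let $\cS\subset\cT\times\cT$ be the set of pairs $(x,y)$ with $y$ a successor of $x$. The projection $\cS\to\cT$ to the first coordinate has finite fibers, and it is a local homeomorphism. Indeed, if $(x,y)\in\cS$ and $x'$ is close to $x$, then $F(W^u_r(x'))$ crosses $\Int\cT$ near $y$. Two such crossings would be close along the leaf, and so they coincide. It follows that summing a continuous compactly supported function on $\cS$ over the fibers gives a continuous function on $\cT$.

A \emph{kernel} is a continuous compactly supported function $p:\cS\to[0,1]$ such that $\sum_yp(x,y)=1$ for every $x\in\cT$. Put
$$
H_p(x)=-\sum_yp(x,y)\log p(x,y).
$$

\begin{lemma}\label{lem-selection}
Let $\cS'\subset\cS$ be open and meet the fiber over every point of $\cT$. There is a kernel supported in $\cS'$ that is positive at no more than $d$ points of each fiber.
\end{lemma}

\begin{proof}
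Cover $\cT$ by finitely many relatively open sets $O_i$ with continuous maps $y_i:O_i\to\cT$ such that $(x,y_i(x))\in\cS'$. Since $\dim\cT\le d-1$, after refining the cover we may assume that no point belongs to more than $d$ of the sets. Take a partition of unity $(\chi_i)$ with supports in the $O_i$, and put
$$
q(x,y)=\sum_{i:\,x\in O_i,\ y_i(x)=y}\chi_i(x).
$$
The graph of each $y_i$ is open in $\cS$, so $q$ is continuous. It has the other required properties by construction.
\end{proof}

\subsubsection{The entropy of a stationary chain}

Let $p$ be a kernel. Let $\Omega$ be the compact space of sequences $(x_k)_{k\ge0}$ with $(x_k,x_{k+1})\in\operatorname{supp}p$ for all $k$, and let $\sigma$ be the shift. Since $d^u(F^{-k}x_k,F^{-k-1}x_{k+1})\le3^{-k}r$, the limit
$$
\pi\bigl((x_k)\bigr)=\lim_{k\to\infty}F^{-k}x_k
$$
defines a continuous map $\Omega\to M$. It satisfies
\begin{equation}\label{eq-shadow}
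\pi\circ\sigma=F\circ\pi,\qquad F^k\pi\bigl((x_j)\bigr)\in W^u_{2r}(x_k).
\end{equation}
Let $\PP_x$ be the law on $\Omega$ of the Markov chain with transition probabilities $p$ started at $x$. It depends continuously on $x$. Thus the stationary laws $\PP$ of the chain form a nonempty compact convex set, and their ergodic components are again stationary laws. Put
$$
\mu_\PP=\frac1n\sum_{j=0}^{n-1}f^j_*\pi_*\PP,
\qquad
\cC(p)=\{\mu_\PP:\PP\text{ is a stationary law}\}.
$$
Then $\cC(p)$ is a compact convex subset of $\cM_f(M)$, and $\mu_\PP$ is ergodic whenever $\PP$ is.

\begin{lemma}\label{lem-entropy}
Every stationary law $\PP$ satisfies $\displaystyle n\,h^u_{\mu_\PP}(f)=\int H_p(x_0)\,d\PP$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop-unstable}(2) we may assume that $\PP$ is ergodic. Let $\nu=\pi_*\PP$, which is ergodic for $F$. The measures $f^j_*\nu$ all have the same unstable entropy for $F$, so $nh^u_{\mu_\PP}(f)=h^u_\nu(F)$.

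The plaques $W^u_{3r}(x)$, $x\in\cT$, are pairwise disjoint. By \eqref{eq-shadow} they form, modulo $\nu$, a measurable partition subordinate to $W^u$. The conditional measure on $W^u_{3r}(x)$ is $\pi_*\PP_x$.

Take $0<\varepsilon<r$, and choose $k_0$ with $4r3^{-k_0}<\varepsilon$. Let $z=\pi((x_j))$ and $z'=\pi((x'_j))$, and consider the Bowen balls of $F$. If $z'\in B^u_k(z,\varepsilon)$, then $d^u(x_j,x_j')<5r$, and so $x_j=x_j'$, for $j\le k$. Conversely, if $x_j=x'_j$ for $j\le k+k_0$, then $z'\in B^u_k(z,\varepsilon)$. Hence
$$
\prod_{j<k+k_0}p(x_j,x_{j+1})\le\pi_*\PP_{x_0}\bigl(B^u_k(z,\varepsilon)\bigr)\le\prod_{j<k}p(x_j,x_{j+1}).
$$
The function $-\log p(x_0,x_1)$ has integral $\int H_p(x_0)\,d\PP<\infty$. Birkhoff's theorem and Proposition \ref{prop-unstable}(1) finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-E}}

\begin{proof}
Successors persist locally and $\cT$ is compact. So there is a continuous compactly supported function $b:\cS\to[0,1]$ that is positive at more than $e^{nh}$ points of each fiber. Let $q$ be given by Lemma \ref{lem-selection} with $\cS'=\cS$, and set
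$$
\omega=b+2d\,q.
$$
Our auxiliary observable is $\log\omega$. The maximum of $\omega$ on each fiber is at least $2$, whereas $\omega\le1$ wherever $q=0$. Thus the maximum is attained at no more than $d$ points. Since $e^{nh}>d$, the function $\omega$ takes at least two positive values on each fiber.

For $t>0$ consider the Gibbs distribution
$$
p_t(x,y)=\frac{\omega(x,y)^t}{\sum_{y'}\omega(x,y')^t}.
$$
Each $p_t$ is a kernel, and $H_{p_t}(x)$ is jointly continuous in $(t,x)$. Differentiation gives
$$
\frac{\partial}{\partial t}H_{p_t}(x)=-t\operatorname{Var}_{p_t(x,\cdot)}\bigl(\log\omega(x,\cdot)\bigr)<0.
$$
Moreover,
$$
\lim_{t\to0}H_{p_t}(x)=\log\#\{y:\omega(x,y)>0\}>nh,
\qquad
\lim_{t\to\infty}H_{p_t}(x)\le\log d<nh.
$$
Consequently there is a unique $t(x)>0$ with $H_{p_{t(x)}}(x)=nh$. Joint continuity and strict monotonicity show that $t(x)$ is continuous.

Therefore $p(x,y)=p_{t(x)}(x,y)$ is a kernel with $H_p\equiv nh$. Take an ergodic stationary law $\PP$ for it. By Lemma \ref{lem-entropy}, the ergodic measure $\mu_\PP$ has unstable entropy $h$.
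\end{proof}

\subsection{Proofs of Theorems \ref{thm-A} and \ref{thm-B}}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Fix a complete $r$-section $\cT$, with constant $R$. Choose $m$ so that $f^mW^u_{r/2}(x)\supset W^u_1(f^mx)$ for every $x$.

(1) Suppose that $0<h<\gamma(f)$, and let $x\in\cT$. The set $f^nW^u_{r/2}(x)$ has volume at least $v_{n-m}$. Each of its points is within leaf distance $R$ of a point of $\Int\cT$. If $R\lambda^{-n}<r/2$, that point is a successor of $x$. So $x$ has at least $c\,v_{n-m}$ successors, where $c>0$ is independent of $x$ and $n$. This exceeds $e^{nh}$ for arbitrarily large $n$, and Theorem \ref{thm-E} applies.

(2) Suppose that $h=0$. For $\psi\in C(M)$ define
$$
V(\psi)=\limsup_{n\to\infty}\frac1n\sup_{x\in M}\ \inf_{z\in W^u_1(x)}S_n\psi(z).
$$
Taking limits of empirical measures shows that some $\mu\in\cM_f(M)$ has $\int\psi\,d\mu\le V(\psi)$. We need two further properties of $V$.

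First, every kernel $p$ on $\cT$, for any iterate $n$, satisfies
\begin{equation}\label{eq-V}
V(\psi)\le\max_{\mu\in\cC(p)}\int\psi\,d\mu.
\end{equation}
Indeed, a fixed iterate of any unit unstable ball contains $W^u_{2r}(x)$ for some $x\in\cT$. The infimum of $S_{kn}\psi$ on this plaque is at most
$$
\int S_{kn}\psi\circ\pi\,d\PP_x
=k\int S_n\psi\circ\pi\ d\Bigl(\frac1k\sum_{j<k}\sigma^j_*\PP_x\Bigr).
$$
As $k\to\infty$, with $x$ allowed to depend on $k$, every limit of the measures in parentheses is a stationary law. This proves \eqref{eq-V}.

Second, for every $\varepsilon>0$ there is a kernel $q$ such that
\begin{equation}\label{eq-low}
\int\psi\,d\mu\le V(\psi)+\varepsilon
\quad\text{and}\quad h^u_\mu(f)\le\varepsilon
\qquad\text{for all }\mu\in\cC(q).
\end{equation}
To see this, note that if $d^u(f^nz,f^nz')\le R+2r$, then $|S_n\psi(z)-S_n\psi(z')|=o(n)$, uniformly in $z$ and $z'$. For large $n$, each $W^u_{r/2}(x)$ with $x\in\cT$ contains a point $z$ with $S_n\psi(z)<n(V(\psi)+\varepsilon/4)$. A point $y\in\Int\cT$ within leaf distance $R$ of $f^nz$ is a successor of $x$, and
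$$
S_n\psi(f^{-n}y)<n\bigl(V(\psi)+\varepsilon/2\bigr).
$$
This inequality defines an open subset of $\cS$ meeting every fiber. Let $q$ be the kernel that Lemma \ref{lem-selection} gives for this subset. The first inequality in \eqref{eq-low} follows from \eqref{eq-shadow} with $k=1$. The second follows from Lemma \ref{lem-entropy}, since $H_q\le\log d$ and $n$ is large.

By Proposition \ref{prop-unstable}(2), the set
$$
\{(\mu,s):\mu\in\cM_f(M),\ 0\le s\le h^u_\mu(f)\}
$$
is compact and convex. By \eqref{eq-low} it is disjoint from the compact convex set $\cC(q)\times\{2\varepsilon\}$. Separate them strictly by a continuous affine functional. Its coefficient of $s$ is nonzero, since both sets have points above $\cC(q)$. We obtain $\varphi\in C(M)$ with
\begin{equation}\label{eq-majorant}
h^u_\mu(f)\le\int\varphi\,d\mu\qquad\text{for all }\mu\in\cM_f(M),
\end{equation}
and with $\int\varphi\,d\mu\le2\varepsilon$ on $\cC(q)$. Now \eqref{eq-V} and \eqref{eq-low} give
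$$
V(\psi+\varphi)\le V(\psi)+3\varepsilon.
$$

Start with $\psi=0$ and repeat this step with $\varepsilon=2^{-1},2^{-2},\ldots$. This produces functions $\varphi_1,\varphi_2,\ldots$ satisfying \eqref{eq-majorant} and $V(\varphi_1+\dots+\varphi_k)\le3$ for every $k$. The compact sets
$$
\Bigl\{\mu\in\cM_f(M):\int(\varphi_1+\dots+\varphi_k)\,d\mu\le3\Bigr\}
$$
are nonempty. They decrease with $k$, because the integrals in \eqref{eq-majorant} are nonnegative. A measure $\mu$ in their intersection satisfies $k\,h^u_\mu(f)\le3$ for every $k$. Hence $h^u_\mu(f)=0$, and the same holds for almost every ergodic component of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Right-invariant vector fields trivialize the tangent bundle of $G/\Gamma$. In this trivialization $Df$ is the constant matrix $A=\operatorname{Ad}(a)\circ D\Phi$. Since $G/\Gamma$ is compact, $|\det A|=1$. Let $J$ be the product, with multiplicities, of the moduli of the eigenvalues of $A$ outside the unit circle. Ruelle's inequality gives $\htop(f)\le\log J$, and there is nothing more to prove if $J=1$.

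If $J>1$, then $f$ is partially hyperbolic. The three bundles are the sums of the generalized eigenspaces for the eigenvalues of modulus less than, equal to and greater than one. The unstable Jacobian is the constant $J$, so $\gamma(f)=\log J$. All center exponents vanish. Theorem \ref{thm-A} and Proposition \ref{prop-unstable}(1) give $[0,\log J)\subset\cH(f)$. By Pesin's formula the Haar measure has entropy $\log J$, and hence so does almost every one of its ergodic components.
\end{proof}

\section{Intermediate entropies for one-dimensional center}\label{sec-center}

In this section we prove Theorem \ref{thm-C}. Theorem \ref{thm-A} and Lemma \ref{lem-reduction} give
\begin{equation}\label{eq-bottom}
[0,\gamma(f))\subset\cH(f).
\end{equation}
Since $\dim E^c=1$, the map $f$ is entropy expansive \cite{DFPV}, and so $\htop(f)\in\cH(f)$. It remains to treat $0<h<\htop(f)$. Fix an ergodic measure $\mu$ and a number $h'$ with
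$$
h<h'<h_\mu(f).
$$

\subsection{The case of a minimal foliation}

\begin{proof}[Proof of Theorem \ref{thm-C} under (H1)]
Replacing $f$ by $f^{-1}$ if necessary, we assume that $W^u$ is dynamically minimal.

We begin with the constants. For small $\rho$, let $\cT(x,\rho)$ be the image under $\exp_x$ of the closed $\rho$-ball of $E^c_x\oplus E^u_x$. By uniform transversality there is $r>0$ such that all these discs are $r$-sections for $W^s$. Enlarge the constant $C$ of Lemma \ref{lem-crossing} so that every point within distance $\rho/C$ of $x$ is within stable distance $\rho$ of $\Int\cT(x,\rho)$.

Apply the Brin--Katok theorem \cite{BK} to $f^{-1}$. It gives $0<\varepsilon<\min\{r,\ell_0,\frac12\}$ and a set $G$ of positive measure such that
$$
\mu\{x':\operatorname{dist}(f^{-j}x,f^{-j}x')\le5\varepsilon\text{ for }0\le j\le n\}\le e^{-nh'}
$$
for all $x\in G$ and all $n\geq n_0$. Call $x$ and $x'$ \emph{$n$-separated} if $\operatorname{dist}(f^{-j}x,f^{-j}x')>5\varepsilon$ for some $0\le j\le n$. For $n\ge n_0$, taking a maximal separated subset shows that
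\begin{equation}\label{eq-count}
\text{each measurable }G'\subset G\text{ contains at least }\mu(G')e^{nh'}\text{ pairwise $n$-separated points.}
\end{equation}

With the notation of Section \ref{subsec-plaques}, write $g_v^k=g_{\hat f^{k-1}v}\circ\dots\circ g_v$. For $0<\rho\le\varepsilon$ put
$$
A_n(\rho)=\{v\in\hat M:g^k_v(\rho)\le\varepsilon\text{ for }0\le k\le n\},
$$
$$
E_n(\rho)=\{x\in M:\hat f^{-n}v\in A_n(\rho)\text{ for one of the two vectors $v$ over }x\}.
$$
We have $f^{-1}E_n(\rho)\subset E_{n-1}(\rho)$. By ergodicity, the set $\limsup_nE_n(\rho)$ has measure zero or one.

\medskip
\emph{Case 1: $\mu(\limsup_nE_n(\rho))=1$ for some $\rho$.} We show that $\gamma(f)\ge h'$.

Cover $M$ by finitely many open balls of radius $\rho/(2C)$. We claim that there is $L$ such that, for each of these balls $B$ and each $x\in M$,
\begin{equation}\label{eq-return}
f^jW^u_1(x)\supset W^u_1(y)\qquad\text{for some }y\in B\text{ and }0\le j\le L.
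\end{equation}
The closure of the union of the unstable leaves through the $\omega$-limit set of $x$ is invariant and saturated, so it equals $M$. Therefore $f^jW^u_{1/2}(x)$ meets $B$ for some $j$ with $\lambda^j\ge2$. This condition is open in $x$ and implies the inclusion in \eqref{eq-return}. Compactness gives $L$.

By the Borel--Cantelli lemma, $\sum_n\mu(G\cap E_n(\rho))=\infty$. Hence $\mu(G\cap E_n(\rho))\ge n^{-2}$ for infinitely many $n$. For such a large $n$, use \eqref{eq-count} to choose at least $n^{-2}e^{nh'}$ pairwise $n$-separated points $x_i\in G\cap E_n(\rho)$. At each $f^{-n}x_i$ there starts an arc $c_i$ of length $\rho$ in the center plaque whose first $n$ iterates stay within $\varepsilon$ of the orbit of $f^{-n}x_i$. A fixed proportion of these arcs have their midpoints in the same ball $B$ of the cover. Keep only those.

Let $y\in B$. By Lemma \ref{lem-crossing}, there are points $z_i\in W^u_\rho(y)$ within stable distance $\rho$ of $c_i$. The orbit of $z_i$ stays within $2\varepsilon$ of that of $f^{-n}x_i$ up to time $n$. Thus any two of the $z_i$ are more than $\varepsilon$ apart at some time between $0$ and $n$. Unstable distances increase, so the points $f^nz_i$ are $\varepsilon$-separated in their leaf. It follows that
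$$
\vol^u(f^nW^u_1(y))\ge c\,n^{-2}e^{nh'},
$$
where $c>0$ is independent of $n$ and $y$. By \eqref{eq-return}, the same lower bound holds for $v_{n+L}$. So $\gamma(f)\ge h'$, and \eqref{eq-bottom} gives $h\in\cH(f)$.

\medskip
\emph{Case 2: $\mu(\limsup_nE_n(\rho))=0$ for every $\rho$.} We apply Theorem \ref{thm-E} to $f^{-1}$.

For almost every $x$ and both vectors $v$ over $x$, the number
$$
\ell(v)=\min\bigl\{g^k_{\hat f^{-k}v}(\varepsilon):k\ge0,\ \hat f^{-k}v\in A_k(\varepsilon)\bigr\}
$$
is a minimum over a nonempty finite set. So $0<\ell(v)\le\varepsilon$. We claim that if $0<\rho'\le\varepsilon$ and $x\notin E_n(\rho')$, then
\begin{equation}\label{eq-backward}
\begin{aligned}
f^{-j}\bigl(c_v[0,\ell(v)]\bigr)&\subset c_{\hat f^{-j}v}[0,\varepsilon]\qquad(0\le j\le n),\\
f^{-n}\bigl(c_v[0,\ell(v)]\bigr)&\subset c_{\hat f^{-n}v}[0,\rho'].
\end{aligned}
\end{equation}
To prove this, put $w_j=\hat f^{j-n}v$, $t_0=\rho'$ and $t_{j+1}=\min\{\varepsilon,g_{w_j}(t_j)\}$. Then $c_{w_{j+1}}[0,t_{j+1}]\subset f(c_{w_j}[0,t_j])$. Since $w_0\notin A_n(\rho')$, some $t_j$ with $j\le n$ equals $\varepsilon$. Let $n-k$ be the last such index. Then $w_{n-k}\in A_k(\varepsilon)$ and $t_n=g^k_{w_{n-k}}(\varepsilon)\ge\ell(v)$. This proves \eqref{eq-backward}.

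Choose $\rho>0$ so small that $(4C+1)\rho\le\varepsilon$ and that
$$
Z=\{x\in G:\ell(v)\ge2C\rho\text{ for both vectors $v$ over }x\}
$$
has positive measure. Let $\rho'=\rho/(3C)$. Take a ball $B$ of radius $\rho'$, with center $x_*$, such that $\mu(Z\cap B)>0$. Put $\cT=\cT(x_*,\rho)$. In the present case $\mu(E_n(\rho'))\to0$. By the ergodic theorem there is therefore $c>0$ such that
$$
Z_n=(Z\cap B\cap f^nB)\setminus E_n(\rho')
$$
has measure at least $c$ for infinitely many $n$. For such a large $n$, choose at least $ce^{nh'}$ pairwise $n$-separated points $x_i\in Z_n$.

Let $y\in\cT$. It is within distance $2\rho$ of every $x_i$. Apply Lemma \ref{lem-crossing} to the arc of length $4C\rho$ centered at $x_i$ in its center plaque. We obtain a point $p_i$ of this arc and a point
$$
z_i\in W^s_{4C\rho}(y)\cap W^u_{4C\rho}(p_i).
$$
By \eqref{eq-backward}, for large $n$,
$$
\operatorname{dist}(f^{-n}z_i,x_*)\le4C\rho\lambda^{-n}+2\rho'<\rho/C.
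$$
Hence some $y_i\in\Int\cT$ is within stable distance $\rho$ of $f^{-n}z_i$. The stable distance from $f^ny_i$ to $y$ is at most $(4C+1)\rho<r$. So $y_i$ is a successor of $y$ for the map $f^{-n}$.

Again by \eqref{eq-backward},
$$
\operatorname{dist}(f^{n-j}y_i,f^{-j}x_i)\le\rho+4C\rho+\varepsilon\le2\varepsilon\qquad(0\le j\le n).
$$
Since the $x_i$ are $n$-separated, the $y_i$ are distinct. Thus every $y\in\cT$ has at least $ce^{nh'}$ successors, and $ce^{nh'}>e^{nh}>d$ for large $n$. Theorem \ref{thm-E} and Lemma \ref{lem-reduction}, both applied to $f^{-1}$, give $h\in\cH(f^{-1})=\cH(f)$.
\end{proof}

\subsection{Perturbations of time-one maps}

We use the following consequences of the stability of the orbit foliation; see \cite[Section 7]{HPS}, and also \cite{PS,BFT}. If $f$ is $C^1$ close to the time-one map of a transitive Anosov flow, it has invariant foliations $W^c$ and $W^{cs}$ tangent to $E^c$ and $E^s\oplus E^c$. The leaves of $W^{cs}$ are subfoliated by $W^c$ and $W^s$. The foliation $W^{cs}$ is homeomorphic to the weak stable foliation of the flow, and so it is minimal. Finally, each point $p$ is joined to $f(p)$ by an oriented center arc whose length lies between two positive constants, and $f$ maps the arc of $p$ to the arc of $f(p)$. In particular, the iterates of short center arcs have uniformly bounded length.

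\begin{proof}[Proof of Theorem \ref{thm-C} under (H2)]
If the center exponent of $\mu$ is positive, Katok's theorem gives $h\in\cH(f)$. Otherwise $h^u_\mu(f)=h_\mu(f)>h'$, and by \eqref{eq-bottom} it suffices to prove that $\gamma(f)\ge h'$.

The $W^{cs}$-holonomy between two nearby small unstable discs slides each point along a short center arc and then along a short stable arc. By minimality and compactness, there are $m$ and $\delta>0$ such that, for all $x,y\in M$, a composition of at most $m$ such holonomies is an embedding
$$
\Theta:W^u_{2\delta}(x)\to W^u_1(y).
$$
The embedding $\Theta_n=f^n\Theta f^{-n}$ is a composition of at most $m$ holonomies that slide along continuously varying center arcs of bounded length and short stable arcs. The bounds do not depend on $n$. By compactness these holonomies are uniformly open. That is, for every $\varepsilon>0$ there is $\varepsilon'>0$, independent of $x$, $y$ and $n$, such that the $\Theta_n$-image of each unstable $\varepsilon/2$-ball in its domain contains an unstable $\varepsilon'$-ball.

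By Proposition \ref{prop-unstable}(1), there are $x$ and $\varepsilon>0$, and a subset of $W^u_\delta(x)$ of positive conditional measure, on which the Bowen balls $B^u_n(z,\varepsilon)$ have conditional measure at most $e^{-nh'}$ for all $n\ge n_0$. Hence, for some $c>0$ and all large $n$, the set $f^nW^u_{2\delta}(x)$ contains $ce^{nh'}$ disjoint unstable balls of radius $\varepsilon/2$. Their images under $\Theta_n$ are disjoint subsets of $f^nW^u_1(y)$, each containing an $\varepsilon'$-ball. Since $y$ is arbitrary, $v_n\ge c'e^{nh'}$ for some $c'>0$. Thus $\gamma(f)\ge h'$.
\end{proof}

\section{Entropy gaps for higher-dimensional center}\label{sec-gap}

\begin{proof}[Proof of Theorem \ref{thm-D}]
It suffices to treat $k=2$, since taking the product with the identity of a torus does not change $\cH(f)$.

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\mathbb T^2$, and let $\phi^s$ be its suspension flow with roof one on the mapping torus $N$. For some integer $T\geq1$, the map $A^T$ has an invariant set conjugate to a full shift of entropy greater than $H$. By Grillenberger's theorem \cite{Grillenberger}, this shift contains a uniquely ergodic subshift of entropy $H$. We regard it as a compact $\phi^T$-invariant subset $Z$ of one fiber of $N$.

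Choose a $C^\infty$ function $a:N\to[0,1]$ whose zero set is $Z$. Choose a $C^\infty$ function $\tau:\mathbb R/2\pi\mathbb Z\to[1,T]$ with $\tau(0)=1$ and $\tau(\pi)=T$. On $N\times\mathbb R/2\pi\mathbb Z$ define
$$
f_\eta(x,t)=\Bigl(\phi^{\tau(t)}x,\ t+\eta\sin^2\tfrac t2\,\bigl(\cos^2\tfrac t2+a(x)\bigr)\Bigr).
$$
The diffeomorphism $f_0$ preserves the stable and unstable bundles of the flow, contracting the first and expanding the second. It acts unipotently on the plane spanned by the flow direction and $\partial_t$. So $f_0$ is partially hyperbolic with two-dimensional center. This is a $C^1$ open property, and it holds for $f=f_\eta$ when $\eta>0$ is small.

The set $\{t=0\}$ is invariant. On its complement, the coordinate $t\in(0,2\pi)$ does not decrease along orbits. It increases strictly except on the invariant set $Z\times\{\pi\}$. Thus every ergodic measure is supported on $N\times\{0\}$ or on $Z\times\{\pi\}$.

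On $N\times\{0\}$ the map is $\phi^1$, which preserves each torus fiber and acts on it as $A$. Its ergodic entropies form the interval $[0,h_0]$. On $Z\times\{\pi\}$ the only invariant measure has entropy $H$. Hence $\cH(f)=[0,h_0]\cup\{H\}$.
\end{proof}

On both invariant sets $Df=Df_0$, so all center exponents of invariant measures vanish. The unstable entropies therefore have the same gap. In particular, $\gamma(f)$ cannot be replaced in Theorem \ref{thm-A} by the supremum of the unstable entropies.

\begin{thebibliography}{99}

\bibitem{BK} M. Brin and A. Katok, On local entropy, in \emph{Geometric Dynamics}, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem{BFT} J. Buzzi, T. Fisher and A. Tahzibi, A dichotomy for measures of maximal entropy near time-one maps of transitive Anosov flows, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem{Crovisier} S. Crovisier, Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems, \emph{Ann. of Math.} 172 (2010).

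\bibitem{DFPV} L. J. D\'iaz, T. Fisher, M. J. Pacifico and J. L. Vieitez, Entropy-expansiveness for partially hyperbolic diffeomorphisms, \emph{Discrete Contin. Dyn. Syst.} 32 (2012).

\bibitem{DGRZ} L. J. D\'iaz, K. Gelfert, M. Rams and J. Zhang, Full flexibility of entropies among ergodic measures for partially hyperbolic diffeomorphisms, arXiv:2505.03079.

\bibitem{Furstenberg} H. Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem{Gelfert} K. Gelfert, Horseshoes for diffeomorphisms preserving hyperbolic measures, \emph{Math. Z.} 283 (2016).

\bibitem{Grillenberger} C. Grillenberger, Constructions of strictly ergodic systems I. Given entropy, \emph{Z. Wahrsch. Verw. Gebiete} 25 (1973).

\bibitem{GSW} L. Guan, P. Sun and W. Wu, Measures of intermediate entropies and homogeneous dynamics, \emph{Nonlinearity} 30 (2017).

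\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HT} X. Hou and X. Tian, Analytic paths of ergodic measures with prescribed invariants, arXiv:2606.22861.

\bibitem{HHW} H. Hu, Y. Hua and W. Wu, Unstable entropies and variational principle for partially hyperbolic diffeomorphisms, \emph{Adv. Math.} 321 (2017).

\bibitem{HSX} Y. Hua, R. Saghin and Z. Xia, Topological entropy and partially hyperbolic diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem{HXX} W. Huang, L. Xu and S. Xu, Ergodic measures of intermediate entropy for affine transformations of nilmanifolds, \emph{Electron. Res. Arch.} 29 (2021).

\bibitem{Katok} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 51 (1980).

\bibitem{Keane} M. Keane, Strongly mixing $g$-measures, \emph{Invent. Math.} 16 (1972).

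\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms. Part II: Relations between entropy, exponents and dimension, \emph{Ann. of Math.} 122 (1985).

\bibitem{LT} W. Lin and X. Tian, Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three, arXiv:2608.15825.

\bibitem{PS} C. Pugh and M. Shub, Stably ergodic dynamical systems and partial hyperbolicity, \emph{J. Complexity} 13 (1997).

\bibitem{QS} A. Quas and T. Soo, Ergodic universality of some topological dynamical systems, \emph{Trans. Amer. Math. Soc.} 368 (2016).

\bibitem{Sun} P. Sun, Ergodic measures of intermediate entropies for dynamical systems with the approximate product property, arXiv:1906.09862.

\bibitem{Ures} R. Ures, Intrinsic ergodicity of partially hyperbolic diffeomorphisms with a hyperbolic linear part, \emph{Proc. Amer. Math. Soc.} 140 (2012).

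\bibitem{YZ} D. Yang and J. Zhang, Non-hyperbolic ergodic measures and horseshoes in partially hyperbolic homoclinic classes, \emph{J. Inst. Math. Jussieu} 19 (2020).

\bibitem{Yang} J. Yang, Entropy along expanding foliations, \emph{Adv. Math.} 389 (2021).

\bibitem{Zhang} J. Zhang, Entropy properties of mostly expanding partially hyperbolic diffeomorphisms, arXiv:2401.12465.

\end{thebibliography}

\end{document}
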